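\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\begin{document}

\begin{center}
{\Large\bf Suppression of collapse at infinite power\\[3pt]
in two-L\'evy-index fractional Kerr media}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract:}
Zhong, Chen, Yan and Malomed found that a second fractional-diffraction term,
with L\'evy index above one, arrests the collapse of localized beams in a
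one-dimensional Kerr medium. Their explanation uses the conservation of a finite
total power. It does not cover modulational instability or rogue waves, which
draw on a background of infinite power. We prove that the collapse is suppressed
without any assumption on the power. If the largest L\'evy index exceeds one,
every bounded and sufficiently smooth input generates a unique global solution of
the self-focusing equation, and the peak amplitude grows at most exponentially
with the propagation distance. The input need not be small, localized or
periodic, and it need not have limits at infinity. Any number of diffraction
terms is allowed, with arbitrary signs, and the smaller indices may be critical
or supercritical. The proof does not use integrability. Its main ingredient is a
multiscale functional which limits the rate at which power can be gathered from
the background.

\section{Introduction}

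The Riesz derivative $|D|^\alpha=(-\partial_x^2)^{\alpha/2}$ with L\'evy index
(LI) $\alpha$ is the kinetic operator of fractional quantum mechanics
\cite{Laskin}. It can be emulated in optical cavities \cite{Longhi} and has been
realized as a fractional dispersion of optical pulses \cite{Liu}. Together with
the self-focusing Kerr term it gives the fractional nonlinear Schr\"odinger
(FNLS) equation. In one dimension the value $\alpha=1$ is critical. For this
value, Krieger, Lenzmann and Rapha\"el \cite{KLR} constructed finite-energy
solutions which collapse after a finite distance.

Zhong, Chen, Yan and Malomed \cite{ZCYM} proposed to prevent the collapse by
means of the two-LI equation
\begin{equation}\label{two}
i\psi_z=\tfrac12\big(a|D|^{\alpha_1}+b|D|^{\alpha_2}\big)\psi-g|\psi|^2\psi .
\end{equation}
Using a variational approximation and simulations, they found that a term with
$\alpha_2>1$ stabilizes the Townes-type solitons of the case $\alpha_1=1$. They
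explained the arrest of the collapse by the scaling of the Hamiltonian
$\mathcal H$ at fixed power $\mathcal P=\int|\psi|^2dx$. They also studied the
modulational instability (MI) of continuous waves (CWs), and observed rogue waves
(RWs) much higher than those of the ordinary cubic equation. Supercritical
indices $\alpha_1<1$ and equations with more than two terms were proposed for
further study. Rigorous results on standing waves for mixed operators can be
found in \cite{CGH,SZZ}.

For finite power, the scaling argument becomes a proof in a standard way
(cf.\ \cite{HS}). If the larger index is $\alpha>1$, the Gagliardo--Nirenberg
inequality gives
\begin{equation}\label{finite}
\||D|^{\alpha/2}\psi\|_{L^2}^2\le
C\big(|\mathcal H|+\mathcal P+\mathcal P^{(2\alpha-1)/(\alpha-1)}\big).
\end{equation}
This bound says nothing about the MI and RW regimes, where $\mathcal P=\infty$.
Subtracting the CW does not help directly, because the renormalized power and
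Hamiltonian have no sign. On a periodic box, (\ref{finite}) diverges with the
size of the box. One may therefore ask whether a peak can collapse by collecting
more and more power from the background.

Global results for non-decaying inputs have so far concerned ordinary
diffraction, $\alpha=2$. Dodson, Soffer and Spencer \cite{DSS} used local
conservation laws to treat bounded data for the lattice equation and for a
regularized continuum equation. In the continuum they need the defocusing sign,
which makes the local energy positive. Klaus and Kunstmann \cite{KK} treated
localized perturbations of periodic waves, and Klaus \cite{Klaus} treated data in
the modulation space $M^{\infty,1}$, again for the defocusing sign. The focusing
equation was reached only recently. Kotani, Wang, Xu and Zhang \cite{KWXZ}
constructed global flows for smooth non-decaying data from the integrable
structure, which is not available for Eq.~(\ref{two}). Athanassoulis \cite{Ath}
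proved global well-posedness in the Zhidkov space, which contains perturbed CWs
but excludes nonconstant periodic fields. We know of no such result for a
focusing fractional equation, even for a Gaussian placed on a CW.

Our results are the following.
\begin{itemize}
\item If the largest LI exceeds one, no bounded, sufficiently smooth input
collapses (Theorem~\ref{main}). For Eq.~(\ref{two}) with indices at most $2$,
three bounded derivatives suffice.
\item The peak amplitude is at most $Ce^{C|z|}$. The rate depends on the input
only through its peak amplitude.
\item The same holds for any finite number of diffraction terms with any signs.
A term with LI above one, however small its coefficient, therefore excludes
both critical and supercritical collapse.
\item All the MI and RW inputs considered in \cite{ZCYM} generate global
solutions, as do smooth almost periodic inputs of any size. Solutions on periodic
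boxes obey a bound independent of the box and converge to the solution on the
line (Corollary~\ref{cor}).
\end{itemize}

Several tools are borrowed. Conservation laws on large windows are used as in
\cite{DSS}. Windows whose size depends on the wavenumber appear in \cite{MMT}.
The quartic correction in Sec.~\ref{high} follows the modified-energy method
\cite{CKSTT,KT}, in a spatially localized form related to \cite{IT}. The new step
is Sec.~\ref{clumps}, which compensates for the missing positivity of the local
Hamiltonian.

Section~2 states the theorem and collects linear estimates. The proof is in
Sec.~3, applications to MI and RWs are in Sec.~4, and Sec.~5 lists what remains
open.

\section{The multi-LI FNLS equation with non-decaying inputs}

\subsection{The model and the main theorem}

Let $D=-i\partial_x$. We study
\begin{equation}\label{eq}
i\psi_z=m(D)\psi-g|\psi|^2\psi,\qquad m(k)=\sum_{j=1}^n c_j|k|^{\alpha_j},
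\qquad 0<\alpha_1<\dots<\alpha_n=:\alpha,
\end{equation}
where $g,c_j\in\R$, $c_n\neq0$ and $\alpha>1$. The case of interest is the
focusing one, $gc_n>0$, although the proof does not use this sign. We rescale $z$
so that $c_n=1$. Since $\overline{\psi(x,-z)}$ is also a solution, it is enough
to consider $z\ge0$. Put
\[
\nu=\alpha-1,\qquad q=\alpha/\nu,\qquad \beta=\min\{\alpha_1,1/2\}.
\]

To separate the singularity of $m$ at $k=0$, take an even
$\theta\in C_c^\infty(\R)$ with $0\le\theta\le1$ and $\theta=1$ near
$\{m\le1\}$. Write
\[
h=(1-\theta)m+\theta,\qquad m(D)=h(D)+B,\qquad \Lambda=h^{1/2}(D).
\]
The symbol $h$ is smooth, even, constant near $0$, and comparable to
$\la k\ra^\alpha$, where $\la k\ra=(1+k^2)^{1/2}$. The operator $B$ has symbol
$\theta(m-1)$. It is convolution with a real even kernel $J$ satisfying
$|J(x)|\le C\la x\ra^{-1-\beta}$. In particular, $m(D)\psi$ is a well-defined
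distribution for bounded $\psi$.

Fix an even function $\phi>0$ such that
\[
\int\phi=1,\qquad \phi\sim\la x\ra^{-1-\beta},\qquad
|\phi^{(j)}|\le C_j\phi,\qquad \operatorname{supp}\hat\phi\subset[-1,1].
\]
It is obtained by convolving $\la x\ra^{-1-\beta}$ with a nonnegative
band-limited Schwartz function. For $R\ge1$ and $y\in\R$ define
\[
\phi_R=R^{-1}\phi(\cdot/R),\qquad w_{R,y}=\phi_R(\cdot-y)^{1/2},\qquad
\|f\|_{[R]}=\sup_y\|w_{R,y}f\|_{2}.
\]
We call $w_{R,y}$ a window of size $R$. Thus $\|f\|_{[R]}^2$ is the largest mean
intensity in such a window. We write $\|\cdot\|_p$ for the $L^p$ norm and
$\la f_1,f_2\ra=\int\bar f_1f_2$.

The letters $N,M,K$ denote dyadic numbers $1,2,4,\dots$. Let $P_{\le N}$ have
symbol $p_1(k/N)$, where $p_1$ is smooth, real, even, equal to $1$ on $[-1,1]$
and supported in $[-2,2]$. Set $P_1=P_{\le1}$, $P_N=P_{\le N}-P_{\le N/2}$ for
$N\ge2$, and $P_{>N}=1-P_{\le N}$. The symbol of $P_N$ is $p_N$, and $f_N=P_Nf$.
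Waves with wavenumber $N$ have group velocity of order $N^\nu$. This suggests the
norm
\[
\|f\|_{X^s}=\sup_N N^s\|f_N\|_{[N^\nu]} .
\]
Let $X^s$ be the closure in this norm of $C_b^\infty$, the space of functions
which are bounded together with all their derivatives. Since
$\|f\|_{[R]}\le\|f\|_\infty$ and $\|f\|_{[R]}\le CR^{-1/2}\|f\|_2$, the space
$X^s$ contains $H^{s-\nu/2}(\R)$ and the H\"older spaces $C_b^\sigma(\R)$ with
$\sigma>s$.

\begin{theorem}\label{main}
Let $\alpha>1$ and $s>\frac32\alpha-1$. For every $\psi_0\in X^s$,
Eq.~(\ref{eq}) has a unique solution $\psi\in C(\R;X^s)$ with $\psi(0)=\psi_0$.
It satisfies
\begin{equation}\label{bound}
\|\psi(z)\|_\infty\le C\,(1+\|\psi_0\|_{X^s})^{\alpha}\,e^{C|z|},
\qquad z\in\R,
\end{equation}
where $C$ depends only on $m$, $g$, $s$ and an upper bound for
$\|\psi_0\|_\infty$. The norm $\|\psi(z)\|_{X^s}$ also grows at most
exponentially. For each $Z$, the map $\psi_0\mapsto\psi\in C([-Z,Z];X^s)$ is
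Lipschitz on bounded sets.
\end{theorem}

\subsection{Windows and Fourier multipliers}

For $1\le R\le R'$ one has
\begin{equation}\label{conv}
\phi_R*\phi_{R'}\sim\phi_{R'},\qquad \phi_R\lesssim (R'/R)\,\phi_{R'},\qquad
\|f\|_{[R']}\lesssim\|f\|_{[R]}\lesssim(R'/R)^{1/2}\|f\|_{[R']}.
\end{equation}
The first relation follows by splitting the convolution integral at $|t|=|x|/2$,
the second is immediate, and the third follows from these two. The norm
$\|\cdot\|_{[R]}$ is translation invariant, so convolution with an integrable
kernel is bounded in it, uniformly in $R$. The kernel of $P_{\le N}$ has bounded
$L^1$ norm and is pointwise $O(NR\,\phi_R)$. H\"older's inequality therefore
gives
\begin{equation}\label{bern}
\|f_N\|_\infty^2\lesssim NR\,\|f_N\|_{[R]}^2,\qquad
\|P_{\le N}f\|_\infty^4\lesssim NR\,\big\|\phi_R*|f|^4\big\|_\infty .
\end{equation}
Hence $X^s\subset L^\infty$ for $s>\alpha/2$, and $\bigcap_sX^s=C_b^\infty$.

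Let $S^r$ be the class of symbols with $|p^{(j)}(k)|\le C_j\la k\ra^{r-j}$ for
all $j$.

\begin{lemma}\label{lin}
Let $w=w_{R,y}$, $p\in S^r$, $\sigma\in\R$ and $f\in C_b^\infty$. Uniformly in
$R\ge1$, in $y$, and in $p$ from a bounded subset of $S^r$,
\begin{gather}
\big\|w^{\pm1}p(D)w^{\mp1}-p(D)\big\|_{H^{\sigma+r-1}\to H^\sigma}\lesssim R^{-1},
\qquad \|w\,p(D)f\|_{H^\sigma}\lesssim\|wf\|_{H^{\sigma+r}},\label{comm}\\
\|w\Lambda f\|_2\sim\|wf\|_{H^{\alpha/2}},\qquad
\|wf\|_{H^\sigma}^2\sim\sum_NN^{2\sigma}\|wf_N\|_2^2,\qquad
\|wf_N\|_{H^\sigma}\lesssim N^\sigma\|wf_N\|_2,\label{LP}\\
|\Im\la wf,w\,h(D)f\ra|\lesssim R^{-1}\|wf\|_{H^{\nu/2}}^2,\qquad
|\Im\la wf,wBf\ra|\lesssim R^{-\beta}\|wf\|_2^2,\label{flux}\\
\int w^2|Bf|^l\lesssim\int w^2|f|^l\qquad(l=2,4).\label{Bw}
\end{gather}
\end{lemma}

\begin{proof}
Let $v=w^{\pm1}$. Then $|v^{(j)}|\lesssim R^{-j}v$ and
$v(x)\lesssim\la x-x'\ra v(x')$. Consequently
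\[
\frac{v(x)}{v(x')}-1=\frac{x-x'}{R}\,\Theta(x,x'),\qquad
\Theta(x,x')=\frac{R}{v(x')}\int_0^1v'\big(x'+t(x-x')\big)\,dt,
\]
where $\Theta$ and all its derivatives are $O(\la x-x'\ra)$. Integration by parts
in $k$ shows that $vp(D)v^{-1}-p(D)$ is the pseudodifferential operator with
amplitude
\[
iR^{-1}\la x-x'\ra^{-2}\,\Theta(x,x')\,(1-\partial_k^2)p'(k).
\]
This is $R^{-1}$ times an amplitude bounded in the standard class
$S^{r-1}_{1,0}$. Such operators map $H^{\sigma+r-1}$ to $H^\sigma$, with norm
controlled by finitely many seminorms \cite{Kumano}. This proves (\ref{comm}).

The first relation in (\ref{LP}) follows by taking $p=h^{\pm1/2}$. For the third,
take $p=N^{-\sigma}\tilde p_N$, where $\tilde p_N=p_{N/2}+p_N+p_{2N}$ and
$p_{1/2}=0$. For the second, let $e_N=\pm1$ be independent random signs, and put
$f^e=\sum e_NN^\sigma f_N$ and $p^e=\sum e_NN^{-\sigma}\tilde p_N$. Then
\[
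\mathbb E\|wf^e\|_2^2=\sum_N N^{2\sigma}\|wf_N\|_2^2,\qquad
f=\mathbb E\,p^e(D)f^e .
\]
The symbols $\sum e_NN^\sigma p_N$ and $p^e$ are bounded in $S^\sigma$ and
$S^{-\sigma}$, so (\ref{comm}) gives both inequalities.

The first bound in (\ref{flux}) follows from (\ref{comm}) with $\sigma=-\nu/2$,
because $\la wf,h(D)(wf)\ra$ is real. For the second, symmetrization gives
\[
|\Im\la wf,wBf\ra|\le\frac12\int|f(x)|^2\int|J(t)|\,|w^2(x+t)-w^2(x)|\,dt\,dx .
\]
We have $\int|t|^{-1-\beta}|\phi(x+t)-\phi(x)|\,dt\lesssim\phi(x)$: use
$|\phi'|\lesssim\phi$ for $|t|\le1$, and $\phi*\phi\lesssim\phi$ for $|t|>1$. By
scaling, the inner integral above is $O(R^{-\beta}w^2(x))$. Finally, (\ref{Bw})
follows from $|Bf|^l\lesssim\phi*|f|^l$ and (\ref{conv}).
\end{proof}

\subsection{Propagation over short distances}

\begin{lemma}\label{local}
For $s>\alpha/2$, Eq.~(\ref{eq}) is locally well posed in $X^s$. A solution
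continues in $X^s$ as long as $\|\psi\|_\infty$ stays bounded. On a bounded
interval, solutions with a common $X^s$ bound depend on their inputs in a
Lipschitz way.
\end{lemma}

\begin{proof}
Let $f\in C_b^\infty$, $u=e^{-izh(D)}f_N$, and let $w$ be a window of size
$N^\nu$. By (\ref{flux}) and (\ref{LP}),
$|\partial_z\|wu\|_2^2|\lesssim\|wu\|_2^2$. Thus $e^{-izh(D)}$ has norm at most
$e^{C|z|}$ on $X^s$. It is strongly continuous because $C_b^\infty$ is dense. The
operator $B$ is bounded on $X^s$.

In $P_N(fu)$, at least one factor must have wavenumber $\gtrsim N$. By
(\ref{conv}),
\[
\sum_{M\gtrsim N}\|f_M\|_{[N^\nu]}\lesssim
\sum_{M\gtrsim N}(M/N)^{\nu/2}M^{-s}\|f\|_{X^s}\lesssim N^{-s}\|f\|_{X^s}.
\]
Hence $\|fu\|_{X^s}\lesssim\|f\|_\infty\|u\|_{X^s}+\|u\|_\infty\|f\|_{X^s}$. All
the assertions now follow from Duhamel's formula, the contraction principle and
Gronwall's inequality.
\end{proof}

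In particular, a solution with input in $C_b^\infty$ stays in $C_b^\infty$
throughout its lifespan.

\section{Suppression of the collapse}

The following heuristic picture guides the proof. A clump of power $\mu$ can
contract to wavenumber $\mu^{1/\nu}$. It then releases energy $\mu^{q+1}$ and
produces group velocities of order $\mu$. To double its power, it must collect
light from a distance of order $\mu$. Each doubling should therefore take a
propagation distance of order one, for every $\alpha>1$.

\subsection{The controlled quantities}

Let $\psi_0\in C_b^\infty$ and fix $I_0\ge1+\|\psi_0\|_\infty^2$. Put
\[
U_0=(1+\|\psi_0\|_{X^s})^2,\qquad \delta=s-\nu/2>\alpha-\tfrac12 .
\]
Fix a distance $Z\ge1$ and a large dyadic number $K$, and let $L=K^\nu$.
\emph{In this section, implicit constants depend only on $m,g,s,I_0$. They do not
depend on $Z$, $K$ or $U_0$.} Define
\[
\cE(z)=\big\|\phi_L*(|\Lambda\psi|^2+|\psi|^4)\big\|_\infty,\qquad
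\cY(z)=\sup_{N\ge K}\varepsilon_N^{-2}\|\psi_N\|_{[N^\nu]}^2,\qquad
\varepsilon_N=K^{-\alpha/2}(K/N)^s,
\]
and $\cU=1+\cE+\cY$. These functions are continuous in $z$. By (\ref{conv}),
$\|P_N\psi_0\|_{[L]}\lesssim N^{-\delta}\|\psi_0\|_{X^s}$. Since
$s>\delta>\alpha/2$, it follows that $\cU(0)\lesssim U_0$.

Until Sec.~\ref{close} we work on an interval $[0,Z']\subset[0,Z]$ on which the
solution exists and
\begin{equation}\label{boot}
\cU(z)\le K^{1/2}.
\end{equation}
We take $K\ge K_*$, where $K_*\ge2^{12}$ depends only on $m$ and is fixed in
Lemma~\ref{res}.

\begin{lemma}\label{size}
Under (\ref{boot}),
\begin{align}
\|\psi\|_\infty&\lesssim K^{\alpha/4},\label{sup}\\
\|\psi_M\|_{[N^\nu]}+\|P_{>M}\psi\|_{[N^\nu]}
&\lesssim\varepsilon_N(N/M)^\delta\,\cU^{1/2}
&&(N\ge K,\ M\ge2^{-12}N),\label{tail}\\
\|P_{>M}(|\psi|^2\psi)\|_{[N^\nu]}
&\lesssim K^{\alpha/2}\varepsilon_N(N/M)^\delta\,\cU^{1/2}
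&&(N\ge K,\ M\ge2^{-9}N),\label{tail3}\\
\|w_{L,y}\psi\|_{H^\sigma}^2&\lesssim K^{2\sigma-\alpha}\,\cU
&&(\text{fixed }\sigma\in[\alpha/2,\delta)).\label{sob}
\end{align}
\end{lemma}

\begin{proof}
By (\ref{LP}), $\|\psi_N\|_{[L]}^2\lesssim N^{-\alpha}\cE$. Also
$L\cE\le K^{\alpha-1/2}$. Splitting at a dyadic $\lambda\sim K^{1/2}$ and using
(\ref{bern}), we find
\[
\|\psi\|_\infty\lesssim(\lambda L\cE)^{1/4}
+\sum_{N>\lambda}N^{-\nu/2}(L\cE)^{1/2}\lesssim K^{\alpha/4}.
\]
For $M\ge K$, the bound on $\psi_M$ in (\ref{tail}) follows from (\ref{conv}) and
the definition of $\cY$. For $M<K$ we have $M\sim N\sim K$, and we use $\cE$
instead. Summation gives the bound on $P_{>M}\psi$.

The operator $P_{>M}$ annihilates the cubic term formed from $P_{\le M/8}\psi$.
So the left side of (\ref{tail3}) is
$\lesssim\|\psi\|_\infty^2\|P_{>M/8}\psi\|_{[N^\nu]}$, which proves
(\ref{tail3}). For (\ref{sob}), use the sum in (\ref{LP}). Bound the wavenumbers
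below $K$ by $\cE$, and the others by (\ref{tail}) with $N=K$.
\end{proof}

\subsection{The rate at which power can be gathered}\label{clumps}

Let $\rho_R=\phi_R*|\psi|^2$ and $\rho_{N,R}=\phi_R*|\psi_N|^2$. The Kerr term
does not contribute to $\partial_z\rho_R$. Hence Lemma~\ref{lin} gives, pointwise
and with some $C_1\ge1$,
\begin{gather}
|\partial_z\rho_R|\le C_1R^{-\beta}\rho_R+C_1R^{-1}\sum_NN^\nu\rho_{N,R},
\label{mass}\\
\sum_N\rho_{N,R}\lesssim\rho_R,\qquad
\sum_NN^\alpha\rho_{N,L}\lesssim\cE.\label{sums}
\end{gather}
Let $R_0\sim Z^{1/\beta}$ be the smallest dyadic number with $R_0^\beta\ge C_1Z$.
We require $K$ to be so large that $L\ge R_0$.

By H\"older's inequality and (\ref{boot}),
$\sum_NN^\nu\rho_{N,L}\lesssim\cE^{1/q}\rho_L^{1/\alpha}\le L^{1/2}(1+\rho_L)$.
Since $\beta\le1/2$, this gives
$\partial_z\rho_L\lesssim L^{-\beta}(1+\rho_L)\le Z^{-1}(1+\rho_L)$. Therefore
\begin{equation}\label{mean}
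\rho_L\lesssim1,\qquad \rho_1\lesssim L\rho_L\lesssim L\qquad\text{on }[0,Z'].
\end{equation}

On smaller scales the mean intensity can rise above its initial level. To measure
the excess, put
\[
r_R=e^{-z/Z}\rho_R,\qquad \vartheta(r)=\min\{(r-I_0)_+,1\},\qquad
\Psi(r)=\int_0^r\vartheta(t)^{2q}\,dt .
\]
Then $r_R\sim\rho_R$. Considering $r\le I_0+1$ and $r\ge I_0+1$ separately, one
sees that
\begin{equation}\label{Psi}
\vartheta(r)^{2q+1}\,r\lesssim\Psi(r).
\end{equation}
Our multiscale functional is
\[
\cW(z)=\Big\|\sum_{R_0\le R\le L}R^q\,\phi_L*\Psi(r_R)\Big\|_\infty,
\]
where $R$ runs over dyadic numbers. Since $\rho_R\le I_0$ at $z=0$, we have
$\cW(0)=0$.

\begin{lemma}\label{Wgrow}
$\displaystyle\cW(z)\lesssim\int_0^z(\cW+\cE)\,dz'$.
\end{lemma}

\begin{proof}
For $R\ge R_0$, the factor $e^{-z/Z}$ absorbs the first term in (\ref{mass}), so
that $\partial_zr_R\le C_1R^{-1}\sum_NN^\nu\rho_{N,R}$. At a given point write
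$\vartheta=\vartheta(r_R)$, and split this sum at $N^\nu=\vartheta R$. By
(\ref{sums}),
\[
R^q\partial_z\Psi(r_R)\lesssim R^q\vartheta^{2q+1}r_R
+\sum_{N^\nu>\vartheta R}R^{q-1}\vartheta^{2q}N^\nu\rho_{N,R}.
\]
The first term is $\lesssim R^q\Psi(r_R)$ by (\ref{Psi}). In the sum we have
$\vartheta\le\min\{1,N^\nu/R\}$. Moreover, $\nu(q-1)=1$ implies
$R^{q-1}N^\nu=N^\alpha(R/N^\nu)^{q-1}$. Thus
\[
R^q\partial_z\Psi(r_R)\lesssim R^q\Psi(r_R)+\sum_N
\min\Big\{\Big(\frac R{N^\nu}\Big)^{q-1},\Big(\frac{N^\nu}R\Big)^{q+1}\Big\}
N^\alpha\rho_{N,R}.
\]
Convolve with $\phi_L$ and use $\phi_L*\rho_{N,R}\lesssim\rho_{N,L}$. Since
$q>1$, the minimum is summable over dyadic $R$, uniformly in $N$. Summing over
$R$, applying (\ref{sums}) and integrating in $z$ proves the lemma.
\end{proof}

The next lemma takes the place of (\ref{finite}).

\begin{lemma}\label{coer}
For every $\epsilon>0$,
\[
\phi_L*|\psi|^4\le\epsilon\,\phi_L*|\Lambda\psi|^2+C_\epsilon(R_0^q+\cW).
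\]
\end{lemma}

\begin{proof}
Apply the inequality
$\|u\|_4^4\lesssim\|u\|_2^{4-2/\alpha}\|u\|_{H^{\alpha/2}}^{2/\alpha}$ to
$u=w_{1,y}\psi$. Since $(2-1/\alpha)q=q+1$, Young's inequality and (\ref{LP})
give
\[
\phi^2*|\psi|^4\le\epsilon\,\phi*|\Lambda\psi|^2+C_\epsilon\rho_1^{q+1}.
\]
We have $\phi_L*\phi^2\sim\phi_L*\phi\sim\phi_L$. It therefore suffices to prove
\begin{equation}\label{cl}
\phi_L*\rho_1^{q+1}\lesssim R_0^q+\cW .
\end{equation}

Let $A$ be a large constant and $E_R=\{x:\rho_1(x)\ge AR\}$. By (\ref{mean}),
$E_R$ is empty for $R>L$. Hence
\begin{equation}\label{layer}
\rho_1^{q+1}\lesssim R_0^q\rho_1+\sum_{R_0\le R\le L}R^q\rho_1\mathbf 1_{E_R}.
\end{equation}
Suppose that $[y-R,y+R]$ contains a point $x\in E_R$. Then
$r_R(y)\gtrsim\rho_R(x)\gtrsim\rho_1(x)/R\ge A$, with constants independent of
$A$. For large $A$ this gives $r_R(y)\ge I_0+1$, and so
$\rho_R(y)\lesssim\Psi(r_R(y))$ by (\ref{Psi}). Using (\ref{conv}), we obtain
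\[
\frac1{2R}\int_{y-R}^{y+R}\rho_1\mathbf 1_{E_R}\,dx
\lesssim(\phi_R*\rho_1)(y)\lesssim\rho_R(y)\lesssim\Psi(r_R(y)).
\]
If the interval misses $E_R$, the left side vanishes. So the left side is
$\lesssim\Psi(r_R(y))$ for every $y$. For $R\le L$, the average of $\phi_L$ over
intervals of length $2R$ is comparable to $\phi_L$. Convolution with $\phi_L$
therefore yields $\phi_L*(\rho_1\mathbf 1_{E_R})\lesssim\phi_L*\Psi(r_R)$.
Together with (\ref{layer}) and $\phi_L*\rho_1\lesssim\rho_L\lesssim1$, this
proves (\ref{cl}).
\end{proof}

\subsection{The local Hamiltonian}

\begin{lemma}\label{Egrow}
$\displaystyle\cE(z)\lesssim U_0+R_0^q+\cW(z)+\int_0^z\cU\,dz'$.
\end{lemma}

\begin{proof}
Let $w=w_{L,y}$ and $H=\int w^2(|\Lambda\psi|^2-\frac g2|\psi|^4)\,dx$. By
Lemma~\ref{coer} with small $\epsilon$,
\[
\int w^2(|\Lambda\psi|^2+|\psi|^4)\,dx\le2H+C(R_0^q+\cW).
\]
Since $|H(0)|\lesssim U_0$, it remains to show that $|H'|\lesssim\cU$.

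Put $G=h(D)\psi-g|\psi|^2\psi$, so that $\psi_z=-i(G+B\psi)$. Put also
\[
\Gamma=(w^{-1}\Lambda w-w\Lambda w^{-1})(w\Lambda\psi),
\quad\text{so that}\quad \Lambda(w^2\Lambda\psi)=w\Gamma+w^2h(D)\psi .
\]
Because $\Re\la wG,-iwG\ra=0$, we have
\begin{equation}\label{dH}
H'=2\Re\la\Gamma,w\psi_z\ra+2\Im\la wG,wB\psi\ra .
\end{equation}
The operators $B$ and $\Lambda$ commute. By Lemma~\ref{lin}, the last term of
(\ref{dH}) is therefore at most a constant times
\[
\|w\,h(D)\psi\|_{H^{-\alpha/2}}\|wB\psi\|_{H^{\alpha/2}}
+\int w^2|\psi|^3|B\psi|\,dx\lesssim\cE .
\]

Fix $0<\gamma<\min\{\nu/2,\ \delta-\alpha+1/2\}$. For $t\in\{0,\pm\gamma\}$,
(\ref{comm}) and (\ref{sob}) give
\begin{equation}\label{Gam}
\|\Gamma\|_{H^{1/2+t}}\lesssim L^{-1}\|w\psi\|_{H^{\alpha-1/2+t}}
\lesssim L^{-1/2}K^t\,\cU^{1/2}.
\end{equation}
Similarly, $\|w\,m(D)\psi\|_{H^{-1/2}}\lesssim L^{1/2}\cU^{1/2}$. So the linear
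part of $\psi_z$ contributes $O(\cU)$ to the first term of (\ref{dH}).

For the cubic part, we use the elementary inequality
$\sum_{j\in\mathbb Z}\sup_{[j,j+1]}|f|^2\le\|f\|_2^2+2\|f\|_2\|f'\|_2$ with
$f=P_N\Gamma$. By (\ref{mean}), $\int_j^{j+1}|\psi|^2\lesssim L$. With
(\ref{Gam}) for $t=\pm\gamma$, this gives
\[
\|\psi\Gamma\|_2\lesssim L^{1/2}\sum_NN^{1/2}\|P_N\Gamma\|_2
\lesssim\cU^{1/2}\sum_N\min\{N/K,K/N\}^\gamma\lesssim\cU^{1/2}.
\]
Hence
$|\la\Gamma,w|\psi|^2\psi\ra|\le\|\psi\Gamma\|_2\,\|w|\psi|^2\|_2\lesssim\cU$.
\end{proof}

\subsection{High wavenumbers}\label{high}

A direct estimate of $\cY$ would give the growth rate $\|\psi\|_\infty^2$, which
may be as large as $K^{\alpha/2}$. A quartic correction reduces it to
$N^{-\alpha}\|\psi\|_\infty^4$, which is bounded for $N\ge K$.

Let $\cA$ be the Banach algebra of Fourier transforms of finite measures, with
the total variation norm. Composition with a linear map does not increase this
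norm. For $\mathbf k=(k_1,k_2,k_3)$ and a function $f$ on $\R$, write
\[
k_4=k_1-k_2+k_3,\qquad \Delta f(\mathbf k)=f(k_1)-f(k_2)+f(k_3)-f(k_4).
\]
Let $\zeta_M(\mathbf k)=\zeta(\mathbf k/M)$ be a smooth dyadic partition of unity
on $\R^3\setminus\{0\}$, with
$\operatorname{supp}\zeta\subset\{1/2\le|\mathbf k|\le2\}$. For $N\ge K$ put
$\tau=p_N^2$. Then $\zeta_M\Delta\tau=0$ unless $M\ge N/4$.

\begin{lemma}\label{res}
If $K_*$ is large enough, then for $N\ge K_*$ and $M\ge N/4$ there is
$b_M\in C_c^\infty(\R^3)$, supported in $\operatorname{supp}\zeta_M$, such that
\[
b_M\,\Delta h=\zeta_M\,\Delta\tau,\qquad
\|b_M\|_\cA\lesssim N^{-\alpha}(M/N)^{2-\alpha}.
\]
\end{lemma}

\begin{proof}
With $\xi=k_1-k_2$ and $\eta=k_3-k_2$,
\[
\Delta f=-\xi\eta\,\cD[f],\qquad
\cD[f]=\int_0^1\!\!\int_0^1f''(k_2+t\xi+t'\eta)\,dt\,dt'.
\]
We take $b_M=\zeta_M\cD[\tau]/\cD[h]$. Clearly
$\|\cD[\tau]\|_\cA\le\|\tau''\|_\cA\lesssim N^{-2}$. Let
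$h^M(k)=M^{-\alpha}h(Mk)$ and $h^\infty(k)=|k|^\alpha$. Since
$\cD[h](M\mathbf k)=M^{\alpha-2}\cD[h^M](\mathbf k)$, it suffices to show that,
for large $M$, $\cD[h^M]$ has no zero on $\operatorname{supp}\zeta$ and
$\zeta/\cD[h^M]$ is bounded in $\cA$.

Because $h$ is constant near $0$, we have
$|\partial_k^j(h^M)'(k)|\le C_j|k|^{\nu-j}$, uniformly in $M\le\infty$. So the
smooth dyadic piece of $(h^M)'$ at $|k|\sim2^{-l}$ has $\cA$ norm
$O(2^{-l\nu})$. Each piece converges in $C^\infty$ as $M\to\infty$. As $\nu>0$,
it follows that $\chi\cdot(h^M)'\to\chi\cdot(h^\infty)'$ in $\cA$ for every
$\chi\in C_c^\infty(\R)$.

Where $\eta\ne0$ we have
\[
\cD[f]=\eta^{-1}\int_0^1\big[f'(k_2+t\xi+\eta)-f'(k_2+t\xi)\big]\,dt,
\]
and a symmetric formula holds where $\xi\neq0$. Near the remaining nonzero
points, where $\xi=\eta=0$ and $k_2\ne0$, $\cD[h^M]$ converges in $C^\infty$.
Take $\tilde\zeta\in C_c^\infty(\R^3\setminus\{0\})$ equal to $1$ near
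$\operatorname{supp}\zeta$. A partition of unity shows that
$\tilde\zeta\,\cD[h^\infty]\in\cA$ and that
\[
d_M:=\tilde\zeta\,\big(\cD[h^M]-\cD[h^\infty]\big)\to0\quad\text{in }\cA .
\]

By strict convexity, $\cD[h^\infty]>0$ away from the origin. Wiener's lemma
\cite{RS} states that if the Fourier transform of an integrable function has no
zero on a compact set, then its reciprocal agrees there with another such
transform. It applies to compactly supported elements of $\cA$. So there is
$V\in\cA$ with $V\cD[h^\infty]=1$ on $\operatorname{supp}\zeta$. Once
$\|Vd_M\|_\cA\le1/2$, the function $\cD[h^M]$ has no zero there, and
$\zeta/\cD[h^M]=\zeta V\sum_{l\ge0}(-Vd_M)^l$ is bounded in $\cA$.
\end{proof}

\begin{lemma}\label{Ygrow}
$\displaystyle\cY(z)\lesssim U_0+\int_0^z\cU\,dz'$.
\end{lemma}

\begin{proof}
Fix $N\ge K$, $R=N^\nu$ and $w=w_{R,y}$, and let $I=\|w\psi_N\|_2^2$. Recall that
the spectrum of $w^2$ lies in $[-1,1]$.

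\smallskip\noindent\emph{Step 1: quartic forms.}
For $b(\mathbf k)=\int e^{-i(k_1x_1-k_2x_2+k_3x_3)}d\mu(x_1,x_2,x_3)$ in $\cA$,
define
\begin{gather*}
T_b(f_1,f_2,f_3)(x)=\int f_1(x-x_1)\overline{f_2(x-x_2)}f_3(x-x_3)\,d\mu,\\
\cQ_b(f_1,f_2,f_3,f_4)=\la w^2f_4,T_b(f_1,f_2,f_3)\ra .
\end{gather*}
Let $p$ be real and even. Multiplying $b$ by $p(k_j)$ amounts to applying $p(D)$
to $f_j$ if $j\le3$, and to $w^2f_4$ if $j=4$. We omit the arguments when they
all equal $\psi$.

Suppose that $b$ is smooth and supported in $\operatorname{supp}\zeta_M$, with
$M\ge N/4$. Split each $f_j$ into $P_{\le M/64}f_j$ and $f_j^+=P_{>M/64}f_j$.
Terms with three or four low factors vanish, since they force $|\mathbf k|<M/2$.
The Cauchy--Schwarz inequality and translation invariance give
\begin{equation}\label{twohigh}
|\cQ_b(f_1,f_2,f_3,f_4)|\lesssim\|b\|_\cA\sum_{i<j}
\|f_i^+\|_{[R]}\|f_j^+\|_{[R]}\prod_{l\ne i,j}\|f_l\|_\infty .
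\end{equation}

We also need commutators with $w^2$. Let $p\in C_c^\infty$ have kernel
$\check p$. Since
$|w^2(x-t)-w^2(x)|\lesssim R^{-1}|t|\la t\ra^2w^2(x)$, we have the pointwise
bound
\begin{equation}\label{pw}
\big|[p(D),w^2]f\big|\lesssim R^{-1}w^2\,(\kappa_p*|f|),\qquad
\kappa_p(t)=|t|\la t\ra^2|\check p(t)| .
\end{equation}

Let $\cQ_b'$ be the form $\cQ_b$ with $w^2f_4$ replaced by $[h(D),w^2]f_4$. The
spectrum of $T_b$ lies in $|k|\le4M$, so in $\cQ'_b$ we may replace $h$ by
$p(k)=h(k)p_1(k/(8M))$. A dyadic decomposition gives
$\|\kappa_p\|_1\lesssim\sum_{M'\le8M}(M')^\nu\lesssim M^\nu$. The commutator
moves spectra by at most $1$, so the splitting argument above still applies. By
(\ref{pw}), $\cQ_b'$ satisfies (\ref{twohigh}) with the additional factor
$M^\nu/R=(M/N)^\nu$.

\smallskip\noindent\emph{Step 2: the derivative of $I$.}
Equation (\ref{eq}) gives
\[
I'=2\Im\la w\psi_N,w\,m(D)\psi_N\ra-2g\Im\la P_N(w^2\psi_N),|\psi|^2\psi\ra .
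\]
By (\ref{flux}) and (\ref{LP}), the first term is
$O(I)=O(\varepsilon_N^2\cU)$.

Let $E$ be either $[P_N,w^2]\psi_N$ or
$[\tau(D),w^2]\psi=[\tau(D),w^2]P_{>N/8}\psi$. For $p=p_N$ or $p=\tau$ we have
$\|\kappa_p\|_1\lesssim1/N$. Hence (\ref{pw}) and (\ref{tail}) give
$\|w^{-1}E\|_2\lesssim N^{-\alpha}\varepsilon_N\cU^{1/2}$. The spectrum of $E$
lies in $|k|\ge N/2-1$, so (\ref{tail3}) yields
\[
|\la E,|\psi|^2\psi\ra|=|\la E,P_{>N/8}(|\psi|^2\psi)\ra|
\lesssim N^{-\alpha}K^{\alpha/2}\varepsilon_N^2\cU\le\varepsilon_N^2\cU .
\]
Put $\Pi=\la w^2\tau(D)\psi,|\psi|^2\psi\ra$. We have shown that
$I'=-2g\Im\Pi+O(\varepsilon_N^2\cU)$ and that
$\cQ_{\tau(k_4)}=\Pi+O(\varepsilon_N^2\cU)$. Directly from the definition,
$\cQ_{\tau(k_2)}=\Pi$ and $\cQ_{\tau(k_1)}=\cQ_{\tau(k_3)}=\bar\Pi$. Therefore
\begin{equation}\label{dI}
I'=\frac g2\Im\cQ_{\Delta\tau}+O(\varepsilon_N^2\cU)
=\frac g2\sum_{M\ge N/4}\Im\cQ_{\zeta_M\Delta\tau}+O(\varepsilon_N^2\cU).
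\end{equation}
The expansion is valid because its partial sums correspond to an approximate
identity and $\psi$ is uniformly continuous. It converges uniformly in $z$ by
(\ref{twohigh}) and (\ref{tail}).

\smallskip\noindent\emph{Step 3: the correction.}
Write $\psi_z=-ih(D)\psi+F$, where $F=ig|\psi|^2\psi-iB\psi$. By
Lemma~\ref{res},
\begin{equation}\label{dQ}
\frac d{dz}\cQ_{b_M}=-i\cQ_{\zeta_M\Delta\tau}-i\cQ'_{b_M}+\mathcal R_M,
\end{equation}
where $\mathcal R_M$ is the sum of the four forms $\cQ_{b_M}$ in which one
argument is replaced by $F$. By Lemma~\ref{size}, $\|F\|_\infty$ and
$\|F^+\|_{[R]}$ obey the same bounds as $\|\psi\|_\infty$ and
$\|\psi^+\|_{[R]}$, multiplied by $K^{\alpha/2}$. Step 1 and Lemma~\ref{res} now
give
\[
K^{\alpha/2}\big(|\cQ_{b_M}|+|\cQ'_{b_M}|\big)+|\mathcal R_M|
\lesssim\Big(\frac KN\Big)^{\alpha}\Big(\frac MN\Big)^{2-\alpha+\nu-2\delta}
\varepsilon_N^2\,\cU .
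\]
The exponent of $M/N$ equals $1-2\delta<0$, so the right side is summable over
$M\ge N/4$. Set
\[
\tilde I=I-\frac g2\sum_{M\ge N/4}\Re\cQ_{b_M}.
\]
By (\ref{boot}),
$|\tilde I-I|\lesssim K^{-\alpha/2}\varepsilon_N^2\cU\le\varepsilon_N^2$. By
(\ref{dI}) and (\ref{dQ}), $|\tilde I'|\lesssim\varepsilon_N^2\cU$. Integrate in
$z$, divide by $\varepsilon_N^2$, and take the supremum over $y$ and $N\ge K$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{close}

Suppose that $K\ge K_*$, that $K^\nu\ge R_0$, and that (\ref{boot}) holds on
$[0,Z']$. Lemmas~\ref{Wgrow}, \ref{Egrow} and \ref{Ygrow} give
\[
\cU(z)+\cW(z)\lesssim U_0+Z^{q/\beta}+\int_0^z(\cU+\cW)\,dz'.
\]
By Gronwall's inequality,
\begin{equation}\label{gron}
\cU(z)\le C_*U_0Z^{q/\beta}e^{C_*Z}\qquad\text{on }[0,Z'],
\end{equation}
where $C_*$ is independent of $K$ and $Z$. We enlarge $C_*$ so that
$\cU(0)\le C_*U_0$ for every $K$.

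Now let $K$ be the smallest dyadic number such that
\[
K\ge K_*,\qquad K^\nu\ge R_0,\qquad K^{1/2}\ge2C_*U_0Z^{q/\beta}e^{C_*Z}.
\]
Then $K\le CU_0^2e^{CZ}$. Assumption (\ref{boot}) holds strictly at $z=0$, and
(\ref{gron}) improves it by a factor of two. By continuity, it holds on the whole
part of $[0,Z]$ on which the solution exists. There (\ref{sup}) gives
\[
\|\psi\|_\infty\lesssim K^{\alpha/4}\le CU_0^{\alpha/2}e^{CZ}.
\]
By Lemma~\ref{local}, the solution exists on all of $[0,Z]$. Since $Z$ is
arbitrary, it is global, and the choice $Z=1+z$ proves (\ref{bound}). Using
$\cY$ for $N\ge K$ and (\ref{sup}) for $N<K$, we also get
$\|\psi\|_{X^s}\lesssim K^{s+\alpha/4}$, which is at most exponential in $Z$.

A general $\psi_0\in X^s$ is a limit of inputs from $C_b^\infty$. The
corresponding solutions obey these bounds uniformly. By the Lipschitz estimate of
Lemma~\ref{local}, they converge in $C([0,Z];X^s)$ for each $Z$, and the limit is
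a solution with the same bounds. Uniqueness and Lipschitz dependence follow from
the same lemma. \qed

\section{Modulationally unstable backgrounds and rogue waves}

\begin{corollary}\label{cor}
Let $\alpha>1$ and $s>\frac32\alpha-1$.
\begin{enumerate}
\item[(i)] Let $\Phi$ be a solution with input in $C_b^\infty$, for example the
CW $e^{igz}$. Let $u_0\in H^\sigma(\R)$ with $\sigma>\alpha-\frac12$. Then the
input $\Phi(0)+u_0$ generates a global solution $\Phi+u$ with
$u\in C(\R;H^\sigma)$. Its peak amplitude grows at most exponentially.
\item[(ii)] If $\psi_0\in X^s$ is almost periodic in the sense of Bohr, then so
is $\psi(\cdot,z)$ for all $z\in\R$.
\item[(iii)] Let $\psi_0^{(j)}$ be bounded in $X^s$ and converge locally
uniformly to $\psi_0\in X^s$. Then the solutions $\psi^{(j)}$ obey
(\ref{bound}) uniformly in $j$, and converge to $\psi$ locally uniformly in
$(x,z)$.
\end{enumerate}
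\end{corollary}

\begin{proof}
(i) The solution $\Phi$ is global and stays in $C_b^\infty$. The group
$e^{-izm(D)}$ is unitary on $H^\sigma$, and $\sigma>1/2$. On bounded intervals
of $z$,
\[
\big\||\Phi+u|^2(\Phi+u)-|\Phi|^2\Phi\big\|_{H^\sigma}
\le C_\Phi(1+\|u\|_\infty^2)\|u\|_{H^\sigma}.
\]
So the equation for $u$ has a local $H^\sigma$ solution, which continues while
$\|u\|_\infty$ is bounded. We have $H^\sigma\subset X^{\sigma+\nu/2}$ and
$\sigma+\nu/2>\frac32\alpha-1$. By uniqueness, $\Phi+u$ is the solution given by
Theorem~\ref{main}, and (\ref{bound}) applies.

(ii) Fix $s'\in(\frac32\alpha-1,s)$. The translates of $\psi_0$ are precompact in
$L^\infty$ and bounded in $X^s$. Hence they are precompact in $X^{s'}$. The flow
is continuous on $X^{s'}$ and commutes with translations. So the translates of
$\psi(\cdot,z)$ are precompact in $L^\infty$, which is Bochner's criterion for
almost periodicity.

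(iii) The uniform bound is part of Theorem~\ref{main}. For $|z|\le Z$, the
functions $P_{>N}\psi^{(j)}$ are $O(N^{s'-s})$ in $X^{s'}\subset L^\infty$. For
fixed $N$, the first derivatives of $P_{\le N}\psi^{(j)}$ in $x$ and $z$ are
bounded uniformly in $j$. The sequence is therefore precompact for locally
uniform convergence. By dominated convergence, any limit inherits both bounds and
solves (\ref{eq}). It thus belongs to $C([-Z,Z];X^{s'})$, and it equals $\psi$ by
uniqueness.
\end{proof}

Part (i) covers the inputs used in \cite{ZCYM} to excite MI and RWs, namely a
unit CW plus a modulated Gaussian or a finite sum of Gaussians. It applies with
arbitrary amplitudes, positions and widths, whenever the larger LI exceeds one.
It also covers the example $a=-1/4$, $b=3/4$, $\alpha_1=2$, $\alpha_2=1$, $g=-1$
of that paper, which is focusing in our sense because $gc_n>0$. For a fixed
input, (\ref{bound}) shows that an RW of large height $A$ cannot appear before a
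distance of order $\log A$.

Part (iii) applies to smooth periodic truncations of an input in $C_b^\infty$,
such as a CW perturbed everywhere by smooth bounded noise. The highest peak
reached up to a given distance stays bounded as the box grows, although the total
power tends to infinity.

\section{Conclusions and discussions}

We have proved that the arrest of collapse found in \cite{ZCYM} does not depend
on the finiteness of the power. One diffraction term with LI above one gives
global propagation for all bounded, sufficiently smooth inputs, whatever
lower-order terms accompany it. The threshold $\alpha>1$ is the natural one,
since collapse does occur for $m(k)=|k|$ \cite{KLR}.

Several questions remain. The theorem concerns the absence of collapse, and does
not address the orbital stability of individual solitons. We do not know whether
exponential growth of the peak can actually occur, and we do not claim that the
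regularity condition $s>\frac32\alpha-1$ is optimal. Finally, the argument of
Sec.~\ref{clumps} is exactly balanced for the Kerr nonlinearity in one dimension:
Lemma~\ref{coer} needs a weight at least $R^q$ in $\cW$, and Lemma~\ref{Wgrow}
allows a weight at most $R^q$. Stronger nonlinearities and two-dimensional Kerr
media on an infinite background would require a different idea.

\end{document}
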